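# Sharp eigenvalue ratios for convex domains and nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that the Neumann eigenvalues of a bounded convex domain satisfy $\mu_k\le k^2\mu_1$ for every $k$, in every dimension. It was known for $k\le3$. We also prove $\mu_{k+1}\le4\mu_k$, which settles a conjecture of Funano with the best constant, and $\mu_k\le C(k/l)^2\mu_l$ for $k\ge l$, with $C$ absolute. All three results hold on compact weighted manifolds of nonnegative Bakry–Émery curvature.

## 1. Introduction

Let $0=\mu_0<\mu_1\le\mu_2\le\cdots$ be the Neumann eigenvalues of a bounded convex domain in $\mathbb R^d$. On an interval, $\mu_k=k^2\mu_1$. It has been conjectured that
$$\mu_k\le k^2\mu_1\tag{1}$$
for every convex domain [1, Conjecture 3.2]. The case $k=2$ goes back to Ashbaugh and Benguria; see [14] for the history. Funano conjectured that $\mu_{k+1}\le C\mu_k$ with $C$ independent of $k$ and $d$, and asked the same question for weighted manifolds ([5, Question 6.1], [6]).

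The best previous results are as follows, with $C$ denoting absolute constants.

- Liu [12] proved $\mu_k\le Ck^2\mu_1$, also on weighted manifolds of nonnegative curvature.
- Tang and Zhang [14] proved (1) for $k=2,3$ on Euclidean convex domains, leaving $k\ge4$ open.
- For convex domains, Funano proved $\mu_{k+1}\le Cd^4\mu_k$ [6] and $\mu_k\le Cd^{10}(k/l)^2\mu_l$ for $k\ge l$ [7].

Call $(M,m)$ *admissible* if $M$ is a compact connected smooth Riemannian manifold whose boundary is empty or has nonnegative second fundamental form, and $dm=e^{-V}d\mathrm{vol}$ with $V$ smooth and $\mathrm{Ric}+\nabla^2V\ge0$. In this case $\mu_k$ denotes the Neumann eigenvalues of $-L$, where $L=\Delta-\nabla V\cdot\nabla$.

The following theorems hold for every admissible $(M,m)$ and every bounded convex domain in $\mathbb R^d$.

**Theorem 1.** *For every $k\ge1$, $\ \mu_k\le k^2\mu_1$.*

**Theorem 2.** *If $\lambda>0$ is an eigenvalue, then $(\lambda,4\lambda]$ contains an eigenvalue. In particular, $\mu_{k+1}\le4\mu_k$ for every $k\ge1$.*

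**Theorem 3.** *There is an absolute constant $C$ such that $\mu_k\le C(k/l)^2\mu_l$ whenever $k\ge l\ge1$.*

The box $(0,1)\times(0,1/k)^{d-1}$ has $\mu_j=j^2\pi^2$ for $j\le k$. Thus Theorem 1 is sharp for every $k$ and $d$, the uniform constant $4$ in Theorem 2 is optimal, and Theorem 3 is optimal up to the value of $C$.

**Method.** Our use of partitions resembles an argument of Cavallina, Funano, Henrot, Lemenant, Lucardesi and Sakaguchi [4]. Their generalized Buser lemma states that
$$\mu_{k_1+\dots+k_j}(\Omega)\ge\min_i\mu_{k_i}(\Omega_i)\tag{2}$$
for a partition of $\Omega$ into pieces $\Omega_i$. They obtain the one-dimensional value $k^2\pi^2/\mathrm{diam}^2$ by cutting a collapsing convex domain into equal slabs.

We use a min–max upper bound, Lemma 4 below, similar in form to (2). The main task is to find the right slabs in a space that is not collapsing. We cut along level sets of $u/|\nabla u|$, where $u$ is a first eigenfunction, and use test functions of amplitude $|\nabla u|^{k^2/2}$. The levels are chosen with a Prüfer angle, the tool used by Ashbaugh and Benguria [2] for ratios in one dimension.

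Combining Theorem 1 with (2) also gives a gluing inequality. If a convex domain $\Omega$ is partitioned into Lipschitz domains $\Omega_1,\dots,\Omega_j$, then
$$\mu_1(\Omega)\ge(k_1+\dots+k_j)^{-2}\min_i\mu_{k_i}(\Omega_i).$$
Equality holds for a thin box cut into slabs of lengths proportional to the $k_i$.

## 2. Preliminaries

A bounded convex domain is a Hausdorff limit of smooth convex domains, and its Neumann eigenvalues are the limits of theirs [8, §3.7]. It therefore suffices to treat admissible $(M,m)$. Integrals over $M$ are taken with respect to $m$. Write
$$\mathcal E(f,g)=\int\nabla f\cdot\nabla g,\qquad\mathcal E(f)=\mathcal E(f,f),\qquad\mathcal R(f)=\mathcal E(f)\Big/\int f^2 .$$
We call functions *disjoint* if the sets where they are nonzero are pairwise disjoint.

**Lemma 4.** *Let $U_1,\dots,U_j$ be disjoint open sets. Suppose that for each $i$ there are $k_i$ disjoint nonzero Lipschitz functions that vanish outside $U_i$ and have $\mathcal R\le\Lambda$. Then $\mu_{k_1+\dots+k_j-1}\le\Lambda$.*

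*Proof.* All these functions are orthogonal in $L^2$ and for $\mathcal E$. Apply the min–max principle to their span. ∎

Rescaling the metric normalizes any chosen positive eigenvalue to $1$. In the rest of this section and in Sections 3 and 4, $u\not\equiv0$ is a Neumann eigenfunction with
$$Lu=-u,\qquad w=|\nabla u|.$$
The function $w$ is Lipschitz. Since $\nabla^2u=0$ almost everywhere on $\{\nabla u=0\}$, we have
$$u=0\quad\text{a.e. on }\{w=0\}.\tag{3}$$

**Lemma 5.** *For every Lipschitz $f\ge0$, $\ \mathcal E(w,f)\le\int wf$.*

*Proof.* Put $w_\varepsilon=(w^2+\varepsilon^2)^{1/2}$. Bochner's formula and $|\nabla w_\varepsilon|\le|\nabla^2u|$ give
$$w_\varepsilon Lw_\varepsilon=\tfrac12Lw^2-|\nabla w_\varepsilon|^2\ge-w^2.$$
On the boundary, $\partial_\nu w^2=-2\,\mathrm{II}(\nabla u,\nabla u)\le0$. Hence $\mathcal E(w_\varepsilon,f)\le\int fw^2/w_\varepsilon\le\int fw$. Let $\varepsilon\to0$. ∎

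## 3. Proof of Theorem 1

Normalize $\mu_1=1$ and fix $k\ge2$. By Lemma 4 it suffices to prove the following.

**Proposition 6.** *For every $\eta>0$ there are $k+1$ disjoint nonzero Lipschitz functions with $\mathcal R\le(1+\eta)^2k^2$.*

Throughout this section,
$$K=k^2,\qquad p=K/2,\qquad P=K-1,\qquad S=S(x)=P-x^2 .$$

### 3.1. Reduction to the line

On $\{w>0\}$ put $\beta=u/w$, so that $\nabla u=w\nabla\beta+\beta\nabla w$. Define locally finite measures on $\mathbb R$, with coordinate $x$, by push-forward:
$$\rho=\beta_*(w^Km),\qquad a=\beta_*(w^K|\nabla\beta|^2m),$$
$$b=\beta_*(w^{K-1}\nabla w\cdot\nabla\beta\;m),\qquad c=\beta_*(w^{K-2}|\nabla w|^2m).$$
Put $J=a+xb$. Since $|\nabla u|^2=w^2$,
$$\rho=a+2xb+x^2c.\tag{4}$$
The matrix measures $\begin{pmatrix}a&b\\b&c\end{pmatrix}$ and $\begin{pmatrix}a&J\\J&\rho\end{pmatrix}$ are push-forwards of Gram matrices, so they are positive semidefinite.

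For $\chi\in C_c^\infty(\mathbb R)$, the function $f=w^P\chi(\beta)$, extended by zero, is Lipschitz. Indeed, it is a locally Lipschitz homogeneous function of $(u,w)$. Inserting it in $\mathcal E(u,f)=\int uf$, and in Lemma 5 when $\chi\ge0$, gives
$$P\int\chi\,d(b+xc)+\int\chi'\,dJ=\int x\chi\,d\rho,\qquad P\int\chi\,dc+\int\chi'\,db\le\int\chi\,d\rho .$$
Thus there is a locally finite measure $Q\ge0$ such that, as distributions,
$$J'=P(b+xc)-x\rho,\qquad b'=Pc-\rho+Q.\tag{5}$$
In particular $J$, $b$ and $a=J-xb$ have densities of locally bounded variation, which we denote by the same letters. From (4) and (5),
$$a'=(P-1)b-xQ,\qquad xJ'+PJ=S\rho.\tag{6}$$

**Lemma 7.** *On each bounded interval, $a$ and $J$ have positive essential infimum.*

*Proof.* The function $u$ changes sign. Hopf's lemma, applied in a small ball in $\{u>0\}$ touching the nodal set, gives an interior point where $u=0$ and $\nabla u\ne0$. At that point $\beta=0$ and $\nabla\beta\neq0$. Hence $a$ and $\rho$ dominate a positive multiple of $dx$ near $x=0$. Since $b$ is locally bounded, $J=a+xb$ is also bounded below by a positive constant near $0$. By the symmetry $u\mapsto-u$, it remains to treat compact subsets of $(0,\infty)$.

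By (6), for almost every $x>0$,
$$x^PJ(x)=\int_{(0,x]}s^{P-1}(P-s^2)\,d\rho(s).$$
By (3), the same integral over $(0,\infty)$ equals $\mathcal E(u,u_+^P)-\int u_+^{P+1}=0$. Therefore we also have
$$x^PJ(x)=\int_{(x,\infty)}s^{P-1}(s^2-P)\,d\rho(s).$$
The measure $\rho$ charges every interval $(0,x)$. It also charges every $(x,\infty)$, by (3) and because $w$ vanishes at a maximum point of $u$. The first formula now gives the claim for $J$ on $(0,\sqrt P]$, and the second gives it on $[\sqrt P,\infty)$.

Positive semidefiniteness gives $J^2\le a\rho_{\rm ac}$, where $\rho_{\rm ac}$ is the density of the absolutely continuous part of $\rho$. So $1/a$ is locally integrable. By (6), $a'\le C\,dx$ locally on $(0,\infty)$. If a one-sided limit of $a$ vanished at some $x_*>0$, we would have $a(x)\le C(x-x_*)$ just to the right of $x_*$. This contradicts the integrability of $1/a$. ∎

We may therefore define a locally finite measure $R=c-(b^2/a)\,dx\ge0$. Then
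$$\rho=(J^2/a)\,dx+x^2R.$$
Suppose $g=w^p\Phi(\beta)$ on $\{\beta\in I\}$, where $I$ is a bounded open interval and $\Phi$ is Lipschitz. The chain rule gives
$$\begin{aligned}\int_{\{\beta\in I\}}|\nabla g|^2&=\int_I\frac{(a\Phi'+pb\Phi)^2}{a}\,dx+p^2\int_I\Phi^2\,dR,\\ \int_{\{\beta\in I\}}g^2&=\int_I\frac{J^2\Phi^2}{a}\,dx+\int_Ix^2\Phi^2\,dR.\end{aligned}\tag{7}$$

### 3.2. An ordinary differential equation

The measures $R$ and $Q$ may be singular, so we change parameter. Let $\sigma=dx+R+Q$, and let $t\mapsto x(t)$ be the continuous nondecreasing inverse of a distribution function of $\sigma$. It is $1$-Lipschitz, maps $\mathbb R$ onto $\mathbb R$, and pushes $dt$ forward to $\sigma$. Each atom of $\sigma$ corresponds to an interval on which $x(t)$ is constant. Put
$$r(t)=\frac{dR}{d\sigma}(x(t))\in[0,1],\qquad q(t)=\frac{dQ}{d\sigma}(x(t))\in[0,1].$$

Regard $a,b,J$ as functions of $t$, interpolating their jumps linearly on those intervals. They are locally Lipschitz, $J=a+xb$ still holds, and $a,J>0$ by Lemma 7. With a dot for $d/dt$, (5) becomes, almost everywhere,
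$$\dot J=\frac Ja(Pb-xJ)\,\dot x+xSr,\qquad\dot b=\frac{Pb^2-J^2}{a}\,\dot x+Sr+q.\tag{8}$$
Define
$$h=x+\frac bJ,\qquad D=\frac aJ=1+x^2-xh>0.$$
For a weighted interval with $u$ increasing, $h$ is just $V'$. When we differentiate $h$ using (8), the terms containing $\dot x$ cancel, leaving
$$\dot h=\frac{DSr+q}{J}.\tag{9}$$

Fix $\eta>0$. For a starting time $t_0$ to be chosen, solve the linear system
$$\begin{aligned}\dot\phi&=\big[(1+\eta)\psi-pb\phi\big]\frac{\dot x}a,\\ \dot\psi&=\big[pb\psi-(1+\eta)KJ^2\phi\big]\frac{\dot x}a+(p^2-Kx^2)\,r\phi,\end{aligned}\tag{10}$$
with $\phi(t_0)=1$ and $\psi(t_0)=0$. Let $\vartheta$ be the continuous argument of the nonzero vector $(\phi,-\psi/(kJ))$, with $\vartheta(t_0)=0$. Equations (8) and (10) give
$$\dot\vartheta=\frac{\dot x}D\big[(1+\eta)k+h\sin\vartheta\cos\vartheta\big]+\frac rJ\,Z,\tag{11}$$
where
$$Z=k(x^2-K/4)\cos^2\vartheta-xS\sin\vartheta\cos\vartheta .$$
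We will show that $\vartheta$ reaches $k\pi$.

### 3.3. A monotone quantity

Treat $(x,h,\vartheta)$ as independent variables in the region $D=1+x^2-xh>0$. For fixed $x$, the allowed values of $h$ form an interval containing $0$. Put
$$G(x,\vartheta)=K\cos^2\vartheta+S\sin^2\vartheta=K-(1+x^2)\sin^2\vartheta,$$
$$\mathcal X=\partial_x+\frac{k+h\sin\vartheta\cos\vartheta}{D}\,\partial_\vartheta,\qquad\mathcal H=\partial_h-\frac G{2kD}\,\partial_\vartheta .$$
The exponent $p=k^2/2$ was chosen to make the next two identities hold.

**Lemma 8.** *We have*
$$SG+2kZ=(S\sin\vartheta-kx\cos\vartheta)^2+\tfrac12K(K-2)\cos^2\vartheta\ \ge0,\tag{12}$$
$$[\mathcal H,\mathcal X]=\frac{Ph\sin^2\vartheta}{kD^2}\,\partial_\vartheta.\tag{13}$$

*Proof.* For (12), expand and use $S+x^2=K-1$.

By continuity it suffices to check (13) in the coordinate $y=\tan\vartheta$. With $f=k(1+y^2)+hy$ and $n=K+Sy^2$,
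$$\mathcal X=\partial_x+\frac fD\,\partial_y,\qquad\mathcal H=\partial_h-\frac n{2kD}\,\partial_y .$$
The coefficient of $\partial_y$ in $2kD^2[\mathcal H,\mathcal X]$ is the sum of the three terms
$$\begin{aligned}2kD^2\,\partial_h(f/D)&=2k(1+x^2)y+2Kx(1+y^2),\\ D^2\,\partial_x(n/D)&=-2xDy^2-(2x-h)(K+Sy^2),\\ fn_y-nf_y&=-2k(1+x^2)y+h(Sy^2-K).\end{aligned}$$
The constant and linear terms in $y$ cancel. The coefficient of $y^2$ is
$$2x(K-S-D)+2hS=2h(x^2+S)=2hP.$$
Since $y^2\partial_y=\sin^2\vartheta\,\partial_\vartheta$, this proves (13). ∎

Follow the integral curve of $\mathcal H$ through $(x,h,\vartheta)$ until $h=0$, and call the resulting angle $T(x,h,\vartheta)$. The function $T$ is smooth, and
$$\mathcal HT=0,\qquad T(x,0,\vartheta)=\vartheta,\qquad T_\vartheta>0.$$
Moreover $T_\vartheta$ is $\pi$-periodic in $\vartheta$. The zeros of $G(x,\cdot)$ are fixed by the flow, so
$$G(x,T)\text{ and }G(x,\vartheta)\text{ have the same sign.}\tag{14}$$
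Define
$$\theta(x)=\frac\pi2+\arctan x,\qquad\Theta=T-k\theta(x).$$

At $h=0$ we have $\mathcal X\Theta=k/(1+x^2)-k\theta'=0$. Since $\mathcal H\Theta=0$, (13) gives
$$\mathcal H(\mathcal X\Theta)=\frac{Ph\sin^2\vartheta}{kD^2}\,T_\vartheta .$$
This is nonnegative for $h\ge0$ and nonpositive for $h\le0$. Integrating along $\mathcal H$ from $h=0$ in either direction, we find that $\mathcal X\Theta\ge0$ everywhere.

Now evaluate $\Theta$ along $(x(t),h(t),\vartheta(t))$. By (9), (11) and $\Theta_h=GT_\vartheta/(2kD)$,
$$\dot\Theta=\Big(\mathcal X\Theta+\frac{\eta kT_\vartheta}D\Big)\dot x+\frac{T_\vartheta}{2kJ}\Big((SG+2kZ)\,r+\frac GD\,q\Big).$$
With (12) and (14), this yields
$$\dot\Theta\ge\frac{\eta kT_\vartheta}D\,\dot x\ge0\qquad\text{at almost every time when }G(x,T)\ge0.\tag{15}$$

### 3.4. The angle reaches $k\pi$

**Lemma 9.** *There are times $t_0<t_1$ such that $x_0=x(t_0)<-\sqrt P$ and $x_1=x(t_1)>\sqrt P$ are not atoms of $\sigma$, and $\vartheta(t_1)\ge k\pi$.*

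*Proof.* For $|x|\le\sqrt P$ we have $G\ge0$ at every angle. By (15), $\Theta$ increases by at least some $\kappa>0$ while $x$ crosses $[-\sqrt P,\sqrt P]$. We can take $\kappa$ independent of $t_0$. Indeed, this part of the curve $(x(t),h(t))$ is compact and does not depend on $t_0$, and $T_\vartheta$ is positive and periodic in $\vartheta$.

For $|x|\ge\sqrt P$ put
$$\alpha(x)=\arcsin\frac k{\sqrt{1+x^2}}=\arcsin(k\sin\theta).$$
Then $G(x,T)\ge0$ exactly when $\operatorname{dist}(T,\pi\mathbb Z)\le\alpha(x)$. Convexity of $\arcsin$ on $[0,1]$ gives $\alpha\ge k\min(\theta,\pi-\theta)$. Choose a non-atom $x_0<-\sqrt P$ so negative that
$$\varepsilon:=\alpha(x_0)+k\theta(x_0)<\kappa .$$

Since $\vartheta(t_0)=0$ and the flow fixes the angle $-\alpha(x_0)$, we have $T>-\alpha(x_0)$ at time $t_0$. Thus $\Theta(t_0)>-\varepsilon$. If $x_0\le x\le-\sqrt P$ and $-\varepsilon\le\Theta\le0$, then
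$$-\alpha(x)\le-\alpha(x_0)\le T\le k\theta(x)\le\alpha(x),$$
so (15) applies. Hence $\Theta\ge-\varepsilon$ until $x$ reaches $-\sqrt P$. Consequently $\Theta\ge\kappa-\varepsilon>0$ when $x$ reaches $\sqrt P$.

Suppose that $\vartheta<k\pi$ at all later times. Then $T<k\pi+\alpha$, because the flow fixes the angle $k\pi+\alpha$. As long as $\Theta\ge0$, we also have $T\ge k\theta\ge k\pi-\alpha$, so (15) applies. Therefore $\Theta\ge\kappa-\varepsilon$ at all later times. But
$$\Theta<k\pi+\alpha-k\theta\le2\alpha(x)\to0\qquad(x\to\infty),$$
a contradiction.

So $\vartheta\ge k\pi$ at some time when $x\ge\sqrt P$. This inequality persists, because the right side of (11) is nonnegative at $\vartheta=k\pi$ when $x^2\ge P\ge K/4$. Choose any later $t_1$ for which $x(t_1)>\sqrt P$ is not an atom. ∎

### 3.5. Cutting into slabs

*Proof of Proposition 6.* Put $s_0=t_0$. For $1\le j\le k$, let $s_j$ be the first time after $t_0$ at which $\vartheta=(j-\frac12)\pi$. Let $s_{k+1}$ be the first time at which $\vartheta=(k+\frac12)\pi$, if this happens by time $t_1$. Otherwise put $s_{k+1}=t_1$.

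Then $\phi$ vanishes at $s_1,\dots,s_k$, and it does not vanish identically on any $[s_j,s_{j+1}]$. Moreover,
$$\phi\psi=0\ \text{ at }s_0,\dots,s_k,\qquad\phi\psi\le0\ \text{ at }s_{k+1}.\tag{16}$$
Since $|\dot\phi|\le C\dot x$ on $[t_0,t_1]$, we can write $\phi(t)=\Phi(x(t))$ with $\Phi$ Lipschitz. By (10), $a\Phi'+pb\Phi=(1+\eta)\psi$ for almost every $x$.

For $0\le j\le k$, put $I_j=(x(s_j),x(s_{j+1}))$ and $g_j=w^p\Phi(\beta)$ on $\{\beta\in I_j\}$. By (7), $g_j$ is not identically zero. From (10),
$$\frac d{dt}(\phi\psi)=(1+\eta)(\psi^2-KJ^2\phi^2)\frac{\dot x}a+(p^2-Kx^2)r\phi^2 .$$
Write $\Lambda=(1+\eta)^2K$. Each endpoint of $I_j$ is a zero of $\Phi$ or a non-atom of $\sigma$. Hence (7) and (16) give
$$\begin{aligned}\int_{\{\beta\in I_j\}}\big(|\nabla g_j|^2-\Lambda g_j^2\big)&=\int_{s_j}^{s_{j+1}}\Big[(1+\eta)^2(\psi^2-KJ^2\phi^2)\frac{\dot x}a+(p^2-\Lambda x^2)r\phi^2\Big]dt\\&\le(1+\eta)\big[\phi\psi\big]_{s_j}^{s_{j+1}}\le0 .\end{aligned}$$

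Extend $g_0$ to the cap $\{u\le x_0w\}$ by $|u/x_0|^p$. If $s_{k+1}=t_1$, extend $g_k$ to the cap $\{u\ge x_1w\}$ by $\Phi(x_1)(u/x_1)^p$. Extend each $g_j$ by zero elsewhere. The values match along the cuts. So each $g_j$ is a locally Lipschitz, $p$-homogeneous function of $(u,w)$, and is Lipschitz on $M$.

On the caps $w^2\le u^2/P$, and therefore
$$|\nabla g_j|^2\le\frac{p^2}P\,g_j^2\le Kg_j^2 .$$
Thus $g_0,\dots,g_k$ are disjoint and satisfy $\mathcal R(g_j)\le\Lambda$. ∎

Lemma 4 gives $\mu_k\le(1+\eta)^2k^2$. Letting $\eta\to0$ proves Theorem 1.

## 4. Proof of Theorem 2

Normalize $\lambda=1$. Tang and Zhang [14] used a quadratic polynomial in $u$, together with inequality (17) below, for the first eigenvalue. For a higher eigenvalue, such a polynomial need not be orthogonal to the lower modes. We avoid the need for orthogonality by using a cubic spectral weight.

Put $A=\int u^2w^2$, $B=\int w^4>0$ and $W=\mathcal E(w^2)$. Lemma 5 with $f=w^3$ gives
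$$3W\le4B.\tag{17}$$
The function $u^2$ satisfies the Neumann condition, and $-L(u^2)=2u^2-2w^2$. Hence
$$\mathcal E(u^2)=4A,\qquad\mathcal E(u^2,w^2)=2A-2B,$$
$$(-L-1)u^2=u^2-2w^2,\qquad(-L-4)u^2=-2(u^2+w^2).$$
Let $\gamma_j$ be the coefficients of $u^2$ in an orthonormal eigenbasis. Then
$$\begin{aligned}\sum_j\mu_j(\mu_j-1)(\mu_j-4)\gamma_j^2&=-2\,\mathcal E(u^2-2w^2,\,u^2+w^2)\\&=-4(A+B-W)\\&=-\tfrac12\mathcal E(u^2+w^2)-\tfrac32(4B-3W)\le0 .\end{aligned}\tag{18}$$
On the other hand,
$$\sum_j\mu_j(\mu_j-1)\gamma_j^2=\mathcal E(u^2,\,u^2-2w^2)=4B>0.$$
So $\gamma_j\ne0$ for some $\mu_j>1$. If $(1,4]$ contained no eigenvalue, every term on the left of (18) would be nonnegative and at least one would be positive. This is a contradiction. ∎

## 5. Proof of Theorem 3

Let $N(s)=\#\{j\ge1:\mu_j\le s^2\}$. We will prove that, for an absolute $c\in(0,1]$,
$$\frac{N(t)}t\ge c\,\frac{N(s)}s\qquad(0<s\le t).\tag{19}$$
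Taking $s=\sqrt{\mu_l}$ and $t=sk/(cl)$ then gives $N(t)\ge k$. This is Theorem 3 with $C=c^{-2}$.

We first cut $M$ into pieces using the radial spectral embedding of Lee, Oveis Gharan and Trevisan [11]. Their general construction loses a logarithm of the number of pieces. A growth bound on $N$ removes this loss.

**Lemma 10.** *There are absolute constants $t_0,C_1\ge1$ and $c_1\in(0,1]$ with the following property. If $N(1)=n\ge1$ and $N(t_0)\le t_0n$, then there are at least $c_1n$ disjoint nonzero nonnegative Lipschitz functions with $\mathcal R\le C_1$.*

*Proof.* Put $\varepsilon=\pi/16$. Fix an integer $\ell\ge1$ with $(\cos\varepsilon)^{2\ell-2}\le1/(16\sqrt{2\ell})$. Set $t_0=\sqrt{2\ell}$ and $\gamma=1/(32t_0)$.

Let $F=(\varphi_1,\dots,\varphi_n)$ consist of orthonormal eigenfunctions for $\mu_1,\dots,\mu_n$, so that $\int|\nabla F|^2\le n$. On $\{F\ne0\}$ define
$$\omega=F/|F|,\qquad d\nu=|F|^2dm,\qquad\delta(y,z)=\arccos|\omega(y)\cdot\omega(z)|.$$
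Then $\delta$ is a pseudometric and $\nu$ has total mass $n$. For every unit vector $e$ we have $\int(\omega\cdot e)^2d\nu=1$. In particular, every $\delta$-ball of radius $4\varepsilon=\pi/4$ has $\nu$-mass at most $2$.

The map $\Psi=|F|\,\omega^{\otimes\ell}$, extended by zero, is Lipschitz. It satisfies $\int|\Psi|^2=n$ and
$$|\nabla\Psi|^2=|\nabla|F||^2+\ell|F|^2|\nabla\omega|^2\le\ell|\nabla F|^2 .$$
Let $\mathsf T$ be the operator on $L^2(m)$ with kernel $\Psi(y)\cdot\Psi(z)$. Let $\Pi$ be the spectral projection of $-L$ onto $[0,2\ell]$. Its rank is $1+N(t_0)\le2t_0n$. Applying $\Pi$ to each component of $\Psi$, we get
$$\operatorname{tr}(\Pi\mathsf T)=\|\Pi\Psi\|_2^2\ge n-\frac{\ell n}{2\ell}=\frac n2 .$$
By the Cauchy–Schwarz inequality for Hilbert–Schmidt operators,
$$\iint(\omega(y)\cdot\omega(z))^{2\ell}\,d\nu\,d\nu=\|\mathsf T\|_{HS}^2\ge\frac{(n/2)^2}{2t_0n}=4\gamma n .$$
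Pairs with $\delta\ge\varepsilon$ contribute at most $(\cos\varepsilon)^{2\ell-2}n\le2\gamma n$. Hence
$$\int\nu(B_\delta(y,\varepsilon))\,d\nu(y)\ge2\gamma n .$$

Call $y$ *heavy* if $\nu(B_\delta(y,\varepsilon))\ge\gamma$. The last integrand is at most $2$, so the heavy points have mass at least $\gamma n/2$. Choose a maximal family of heavy points $y_1,\dots,y_{n'}$ at mutual distance at least $4\varepsilon$. Their $4\varepsilon$-balls cover the heavy points, so $n'\ge\gamma n/4$.

The functions
$$f_i=|F|\min\{1,\,(2-\delta(\cdot,y_i)/\varepsilon)_+\}$$
are Lipschitz and disjoint, and $\int f_i^2\ge\gamma$. Also $|\nabla f_i|^2\le(1+\varepsilon^{-2})|\nabla F|^2$, so disjointness gives $\sum_i\mathcal E(f_i)\le27n$. At least half of the $f_i$ therefore have $\mathcal E(f_i)\le54n/n'\le216/\gamma$. Take $c_1=\gamma/8$ and $C_1=216/\gamma^2$. ∎

The next lemma is a local form of the improved Cheeger inequality of Kwok, Lau, Lee, Oveis Gharan and Trevisan [9]; see also [12]. We write $\operatorname{Per}$ for the weighted perimeter relative to the interior of $M$.

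**Lemma 11.** *Let $f\ge0$ be a nonzero Lipschitz function with $\mathcal R(f)\le E$, where $E>0$. Let $t>0$, and let $j\ge1$ be an integer. Then at least one of the following holds.*

1. *There are $j$ disjoint nonzero Lipschitz functions that vanish outside $\{f>0\}$ and have $\mathcal R\le t^2$.*
2. *Some $A\subset\{f>0\}$ has $m(A)>0$ and $\operatorname{Per}(A)\le(12jE/t)\,m(A)$.*

*Proof.* Normalize $\int f^2=1$. Put $\gamma=E/(jt^2)$ and $s_0=0$. Given $s_{i-1}$, stop if $\int(f-s_{i-1})_+^2<\gamma$. Otherwise, by continuity, choose $s_i>s_{i-1}$ so that
$$f_i=\min(f-s_{i-1},\,s_i-f)_+$$
has $\int f_i^2=\gamma$. The $f_i$ are disjoint and $\sum_i\mathcal E(f_i)\le E$. If $2j$ of them are produced, at least $j$ have energy at most $E/j$. This gives the first alternative.

Otherwise the set $\Sigma$ of thresholds has at most $2j$ points, and
$$\int\operatorname{dist}(f,\Sigma)^2\le2j\gamma=2E/t^2.$$
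Put $v=\int_0^f\operatorname{dist}(s,\Sigma)\,ds$. The set $\Sigma$ cuts $[0,f]$ into at most $2j$ intervals, and each contributes at least a quarter of its squared length to $v$. Hence $v\ge f^2/(8j)$. By Cauchy–Schwarz,
$$\int|\nabla v|\le\frac{\sqrt2E}t\le\frac{12jE}t\int v .$$
The coarea formula now gives a superlevel set of $v$ satisfying the second alternative. ∎

**Lemma 12.** *If $q$ disjoint sets $A_i$ of positive measure satisfy $\operatorname{Per}(A_i)\le\xi\,m(A_i)$ with $\xi>0$, then $1+N(3\xi)\ge q/2$.*

*Proof.* On an admissible space, the Bakry–Ledoux estimate $\|\nabla e^{\tau L}g\|_\infty\le(2\tau)^{-1/2}\|g\|_\infty$ holds. By duality it gives Ledoux's inequality
$$\|1_A-e^{\tau L}1_A\|_1\le\sqrt{2\tau}\operatorname{Per}(A).$$
See [3, 10], and [13, §2] for convex boundaries. The left side equals $2\langle(1-e^{\tau L})1_A,1_A\rangle$.

Take $\tau=1/(8\xi^2)$ and $e_i=1_{A_i}/\sqrt{m(A_i)}$. Then $\langle(1-e^{\tau L})e_i,e_i\rangle\le1/4$. Let $\Pi$ be the spectral projection of $-L$ onto $[0,8\xi^2]$. Since $1-e^{-1}>1/2$, we get $\|\Pi e_i\|_2^2\ge1/2$. The $e_i$ are orthonormal, so $\operatorname{rank}\Pi\ge q/2$. ∎

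*Proof of (19).* We may assume $N(s)>0$. Replace $s$ by a maximizer of $N(s)/s$ on $(0,t]$, and rescale so that $s=1$. With $n=N(1)$, we have $t\ge1$ and
$$N(s')\le ns'\qquad(0<s'\le t).\tag{20}$$
We must show that $N(t)\ge cnt$.

If $t<t_0$, then $N(t)\ge n\ge nt/t_0$. If $n<8/c_1$, then Theorem 1 and $\mu_1\le1$ give $N(t)\ge\lfloor t\rfloor\ge c_1nt/16$. So assume $t\ge t_0$ and $n\ge8/c_1$.

By (20), Lemma 10 provides $q\ge c_1n$ disjoint functions. Apply Lemma 11 to each of them, with $E=C_1$ and
$$j=\Big\lfloor\frac{2(N(t)+1)}q\Big\rfloor+1\le\frac{5N(t)}{c_1n}.$$
If $q'$ of them satisfy the first alternative, Lemma 4 gives $q'j\le N(t)+1$. Hence $q'<q/2$. We therefore obtain at least $q/2$ disjoint sets with $\operatorname{Per}(A)\le\xi\,m(A)$, where
$$\xi=\frac{60C_1}{c_1}\cdot\frac{N(t)}{nt}.$$
By Lemma 12,
$$N(3\xi)\ge c_1n/4-1\ge c_1n/8.$$
If $3\xi\le t$, then (20) gives $\xi\ge c_1/24$. If $3\xi>t$, the same bound holds because $t\ge1$. Thus
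$$N(t)\ge\frac{c_1^2}{1440\,C_1}\,nt .$$
This proves (19) and Theorem 3. ∎
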